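\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title[Positively curved metrics on $\mathsf{SU}(2m+1)/\mathsf{SO}(2m+1)$]{Positively curved metrics on $\mathsf{SU}(2m+1)/\mathsf{SO}(2m+1)$ and $\mathsf G_2/\mathsf{SO}(4)$ cannot have Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\G}{\mathsf G}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
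\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the symmetric spaces $\SU(n)/\SO(n)$, with $n\geq3$ odd, and $\G_2/\SO(4)$ carry no metric with positive sectional curvature and a nontrivial Killing field. For $\SU(n)/\SO(n)$, the obstruction comes from a sharp lower bound on the dimension of fixed point sets, valid for arbitrary smooth actions.
\end{abstract}
\maketitle

\section{Introduction}

The generalized Hopf conjecture predicts that compact symmetric spaces of rank at least two admit no Riemannian metric with positive sectional curvature ($\sec>0$), see e.g.~\cite{kennard}. It has recently been disproved for several products, starting with the work of Brendle and Hung~\cite{BH} on $S^2\times S^2$, but it remains open for irreducible spaces. The classical evidence for it is the theorem of Hsiang and Kleiner~\cite{HK}, according to which a metric with $\sec>0$ on $S^2\times S^2$ has no nontrivial Killing field. We obtain the same conclusion for an infinite family of irreducible symmetric spaces, of unbounded rank:

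\begin{mainthm}\label{mainthmA}
Let $M$ be $\SU(n)/\SO(n)$, with $n\geq3$ odd, or $\G_2/\SO(4)$. Then $M$ admits no Riemannian metric with $\sec>0$ and infinite isometry group.
\end{mainthm}

One cannot expect this for all symmetric spaces of higher rank, since $S^2\times S^3$ and $S^7\times S^7$ are now known to carry positively curved metrics with continuous symmetry~\cite{jiang,circle}. The obstructions in the literature that we know to apply to the spaces in Theorem~\ref{mainthmA} assume more than a circle action. Those of Kennard~\cite{kennard} and Amann and Kennard~\cite{AK} require a torus whose rank grows logarithmically with the dimension. In even dimensions, an isometric $T^4$-action forces the Euler characteristic to be positive \cite{KWW,nienhaus}, which excludes $\SU(n)/\SO(n)$ for $n\equiv1 \bmod 4$; an improvement to $T^3$ is reported in \cite{circle}. In dimensions $5$ and $8$, the classifications of Rong~\cite{rong} and Fang and Rong~\cite{FR} require $T^2$ and $T^3$, respectively.

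Our proof needs much less than a Killing field. On $\SU(n)/\SO(n)$, it rules out a single isometry of order $4$, even if $\sec>0$ is relaxed to positivity of the intermediate Ricci curvature $\Ric_k$ with $k\leq\frac{n-1}{2}$. On $\G_2/\SO(4)$, it rules out all isometric involutions. See Theorems~\ref{thm:SUSO} and \ref{thm:G2}. The main step is the following statement, in which curvature plays no role:

\begin{mainthm}\label{mainthmB}
Let $M=\SU(2m+1)/\SO(2m+1)$, $m\geq1$, and let $\phi$ be any diffeomorphism of $M$ of order $4$. The fixed point set $F$ of $\phi^2$ is nonempty and connected, and
\begin{equation*}
2\dim F-\dim M\geq m.
\end{equation*}
If $F$ is orientable, then $2\dim F-\dim M\geq 3m$.
\end{mainthm}

Involutions that fix more than half of the dimensions are a powerful tool in positive curvature, due to the Connectedness Lemma of Wilking~\cite{wilking}. They are usually found by a counting argument inside a torus of large rank. Here, they are forced by the topology of $M$.

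To see what happens in the simplest case, write $\SU(n)/\SO(n)$ as the set of symmetric matrices $S\in\SU(n)$, on which $A\in\SU(n)$ acts by $S\mapsto ASA^{\mathrm t}$. Let $n=p+q$, with $p,q>0$ and $q$ even. The involution given by $\diag(I_p,-I_q)$ is the square of a diffeomorphism of order $4$, and it fixes precisely the block diagonal matrices. Thus
\begin{equation*}
\dim F=\tfrac{p(p+1)}2+\tfrac{q(q+1)}2-1,
\end{equation*}
and the first bound in Theorem~\ref{mainthmB} is attained if $\{p,q\}=\{m,m+1\}$. The determinant of the first block fibers $F$ over a circle, so this involution certainly preserves no metric with $\sec>0$. The difficulty is that an isometry of an unknown metric need not resemble this example. We get around it by observing that, for odd $n$, the mod $2$ cohomology of $M$ is generated by the Stiefel--Whitney classes of $TM$, which are equivariant for \emph{every} smooth action. An argument with $\Sq^1$ shows that the cohomology of $F$ needs as many generators as that of $M$. At most two of these have any given degree, which makes $\dim F$ large.

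Theorem~\ref{mainthmA} does not decide whether these spaces admit metrics with $\sec>0$ and finite isometry group, as $S^2\times S^2$ does. It also leaves open the case of even $n\geq4$, for which Theorem~\ref{mainthmB} has no analogue, see Remark~\ref{rem:sharp}.

In Section~\ref{sec:prelim}, we collect the tools needed from positive curvature, equivariant cohomology, and commutative algebra. The cohomology rings of $\SU(n)/\SO(n)$ and $\G_2/\SO(4)$ are described in Section~\ref{sec:spaces}. We prove Theorem~\ref{mainthmB} in Section~\ref{sec:fixed}, and Theorem~\ref{mainthmA} in Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

All manifolds and actions are smooth. Cohomology has coefficients in $\F$, unless otherwise indicated.

\subsection{Connectedness Lemma}
A Riemannian manifold has $\Ric_k>0$ if $\sum_{i=1}^k\sec(v\wedge e_i)>0$ for all orthonormal vectors $v,e_1,\dots,e_k$. In particular, $\Ric_1>0$ means $\sec>0$. The following is due to Wilking~\cite[Thm.~2.1, Rem.~2.4]{wilking}, see also \cite{GW}.

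\begin{proposition}[Connectedness Lemma]\label{prop:conn}
Let $M$ be a closed connected Riemannian manifold with $\Ric_k>0$, and $F\subset M$ be a closed embedded totally geodesic submanifold. The inclusion $F\hookrightarrow M$ is $\ell$-connected, where
\begin{equation*}
\ell=2\dim F-\dim M+2-k.
\end{equation*}
In particular, $H^i(M)\to H^i(F)$ is an isomorphism for all $i<\ell$.
\end{proposition}

\subsection{Equivariant cohomology}
References for the facts below are \cite{AP,bredon}. Let a finite group $\Gamma$ act on a closed connected manifold $M$, and let $H^*_\Gamma(M)$ be the cohomology of the Borel construction $M_\Gamma=E\Gamma\times_\Gamma M$. The Stiefel--Whitney classes $W_j\in H^j_\Gamma(M)$ of the vector bundle $(TM)_\Gamma\to M_\Gamma$ are compatible with passing to subgroups, and they restrict to $w_j(TM)$ on the fiber $M$. By the Leray--Hirsch Theorem, homogeneous classes in $H^*_\Gamma(M)$ that restrict to a basis of $H^*(M)$ form a basis of $H^*_\Gamma(M)$ over $H^*(B\Gamma)$.

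We write $H^*(B\Z_2)=\F[t]$, with $\deg t=1$. The ring $H^*(B\Z_4)$ is generated by classes of degrees $1$ and $2$, which restrict on the subgroup $\Z_2$ to $0$ and $t^2$. Hence
\begin{equation}\label{eq:Z4}
\operatorname{im}\big(H^*(B\Z_4)\to H^*(B\Z_2)\big)=\F[t^2].
\end{equation}

Now let $\Z_2$ act on $M$ with fixed point set $F$. By the Localization Theorem, the restriction $H^*_{\Z_2}(M)\to H^*_{\Z_2}(F)=H^*(F)[t]$ becomes an isomorphism once $t$ is inverted. Setting $t=1$, we obtain an isomorphism of ungraded algebras
\begin{equation}\label{eq:local}
H^*_{\Z_2}(M)/(t-1)\cong H^*(F).
\end{equation}
The idea of using \eqref{eq:local} to study $H^*(F)$ as a deformation of $H^*(M)$ goes back to Hsiang and Puppe, see \cite{hsiang,AP}. If $F_0$ is a component of $F$, with normal bundle $\nu$ of rank $c$, then $\Z_2$ acts trivially on $TF_0$ and by $-1$ on $\nu$. Therefore, in $H^*(F_0)[t]$,
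\begin{equation}\label{eq:restr}
\sum_{j\geq0} W_j\big|_{F_0}=w(TF_0)\,\sum_{j=0}^c w_j(\nu)\,(1+t)^{c-j}.
\end{equation}

\subsection{Complete intersections}
The next estimate is a version over $\F$ of an inequality of Friedlander and Halperin~\cite{FH} from rational homotopy theory.

\begin{lemma}\label{lem:ci}
Let $A=\bigoplus_{i\geq0}A^i$ be a finite-dimensional commutative graded algebra with $A^0=\F$. Suppose that, as an ungraded algebra, $A\cong S/(r_1,\dots,r_l)$, where $(S,\mathfrak n)$ is a regular local ring of dimension $l$, and $r_i\in\mathfrak n^2$ for all $i$. Then a minimal set of homogeneous generators of $A$ has $l$ elements, and their degrees $d_1,\dots,d_l$ satisfy
\begin{equation*}
\max\{i: A^i\neq0\}\geq d_1+\dots+d_l.
\end{equation*}
Moreover, $\dim_{\F}A\geq2^l$.
\end{lemma}

\begin{proof}
The only maximal ideal of $A$ is $A^+=\bigoplus_{i>0}A^i$, and $A^+/(A^+)^2\cong\mathfrak n/\mathfrak n^2$ has dimension $l$. Thus $A=\F[y_1,\dots,y_l]/J$, where $\deg y_i=d_i$, and $J\subset(y_1,\dots,y_l)^2$ is a homogeneous ideal. If a local ring is presented as the quotient of a regular local ring by an ideal contained in the square of the maximal ideal, then the minimal number of generators of that ideal does not depend on the presentation \cite[Thm.~21.1]{matsumura}. So $J$ is generated by $l$ homogeneous polynomials $f_1,\dots,f_l$, say of degrees $e_1,\dots,e_l$. As $A$ is finite-dimensional, they form a regular sequence, and
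\begin{equation}\label{eq:poincare}
\sum_i (\dim A^i)\,T^i=\prod_{i=1}^l\frac{1-T^{e_i}}{1-T^{d_i}}.
\end{equation}

Reorder so that $d_1\geq\dots\geq d_l$ and $e_1\geq\dots\geq e_l$. For each $i$, the quotient $A/(y_{i+1},\dots,y_l)$ of $\F[y_1,\dots,y_i]$ is finite-dimensional. By Krull's height theorem, at least $i$ of the $f_j$ must contain a monomial in $y_1,\dots,y_i$ alone. Such a monomial has at least two factors, hence degree at least $2d_i$. This shows that $e_i\geq2d_i$. The polynomial \eqref{eq:poincare} therefore has degree $\sum_i(e_i-d_i)\geq\sum_i d_i$, and its value at $T=1$ is $\prod_i e_i/d_i\geq2^l$.
\end{proof}

\section{\texorpdfstring{Cohomology of $\SU(n)/\SO(n)$ and $\G_2/\SO(4)$}{Cohomology of SU(n)/SO(n) and G2/SO(4)}}\label{sec:spaces}

\subsection{\texorpdfstring{The spaces $\SU(n)/\SO(n)$}{The spaces SU(n)/SO(n)}}
Let $\xi$ be the vector bundle over $\SU(n)/\SO(n)$ associated to the standard representation of $\SO(n)$. The universal Chern class $c_j$ restricts to $w_j^2$ in $H^*(B\SO(n))$, and it is classical \cite{borel,MT} that
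\begin{equation}\label{eq:borel}
H^*(\SU(n)/\SO(n))=\F\big[w_2(\xi),\dots,w_n(\xi)\big]\big/\big(w_2(\xi)^2,\dots,w_n(\xi)^2\big).
\end{equation}
An arbitrary action has no reason to lift to $\xi$, so we replace $\xi$ with the tangent bundle.

\begin{proposition}\label{prop:SW}
If $n\geq3$ is odd, then $M=\SU(n)/\SO(n)$ satisfies
\begin{equation}\label{eq:hyp}
H^*(M)=\F[w_2,\dots,w_n]/(w_2^2,\dots,w_n^2),\quad\text{where } w_j=w_j(TM).
\end{equation}
\end{proposition}

\begin{proof}
The isotropy representation is that on traceless symmetric matrices, so $TM\oplus\R\cong\Sym^2\xi$. If $x_1,\dots,x_n$ are the formal Stiefel--Whitney roots of $\xi$, then
\begin{equation*}
w(TM)=\prod_{a<b}(1+x_a+x_b).
\end{equation*}
We expand this product over $\Z$. Let $\sigma_j$ and $p_j$ be the elementary symmetric polynomials and power sums in the $x_a$, and let $E_j$ and $P_j$ be those in the $x_a+x_b$, $a<b$. For $1\leq j\leq n$, we have
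\begin{equation*}
P_j=\tfrac12\sum_{a,b}(x_a+x_b)^j-2^{j-1}p_j=(n-2^{j-1})\,p_j+\tfrac12\sum_{0<i<j}\tbinom ji\, p_i\,p_{j-i}.
\end{equation*}
Modulo decomposable elements of $\Q[\sigma_1,\dots,\sigma_n]$, Newton's identities read $p_j\equiv(-1)^{j-1}j\,\sigma_j$ and $P_j\equiv(-1)^{j-1}j\,E_j$. So the coefficient of $\sigma_j$ in $E_j\in\Z[\sigma_1,\dots,\sigma_n]$ is $n-2^{j-1}$, which is odd for $j\geq2$.

Reducing mod $2$, we see that $w_j(TM)+w_j(\xi)$ is decomposable for $2\leq j\leq n$. Hence $w_2,\dots,w_n$ generate $H^*(M)$. By \eqref{eq:borel}, all classes of positive degree have square zero, and $\dim H^*(M)=2^{n-1}$. This implies \eqref{eq:hyp}.
\end{proof}

\begin{remark}
Property \eqref{eq:hyp} is all that we shall use about $\SU(n)/\SO(n)$. Since Stiefel--Whitney classes of closed manifolds are homotopy invariants, it also holds for every closed manifold homotopy equivalent to this space.
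\end{remark}

\subsection{\texorpdfstring{The space $\G_2/\SO(4)$}{The space G2/SO(4)}}
The $8$-manifold $M=\G_2/\SO(4)$ is simply connected. According to Borel and Hirzebruch~\cite[\S17]{BoHi}, its rational Poincar\'e polynomial is $1+T^4+T^8$, and
\begin{equation}\label{eq:G2}
H^*(M)=\F[u_2,u_3]/(u_2^3+u_3^2,\;u_2^2u_3),\qquad \deg u_j=j,\quad \Sq^1u_2=u_3.
\end{equation}
Thus $H^i(M)\cong\F$ for $i=0,2,3,4,5,6,8$, and $H^i(M)=0$ otherwise. The group $H^6(M)$ is spanned by $u_3^2$, and $\Sq^2(u_3^2)=(\Sq^1u_3)^2=0$. So the second Wu class vanishes, and $w_2(TM)=0$.

\section{Fixed point sets of large dimension}\label{sec:fixed}

We now prove Theorem~\ref{mainthmB}. Throughout this section, $n=2m+1\geq3$, and $M$ is any closed manifold that satisfies \eqref{eq:hyp}. In particular, $M$ is connected, $H^1(M)=0$, and
\begin{equation}\label{eq:dimM}
\dim M=2+3+\dots+n=2m^2+3m.
\end{equation}
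Let $\phi$ be a diffeomorphism of order $4$. It generates an action of $\Z_4$, whose subgroup $\Z_2$ is generated by $\phi^2$ and has fixed point set $F$. Since $M$ is orientable, the square $\phi^2$ preserves orientation. Consequently, \emph{every component of $F$ has even codimension}.

\subsection{Deformed relations}
For $I\subset\{2,\dots,n\}$, set $|I|=\sum_{j\in I}j$ and $W_I=\prod_{j\in I}W_j$. We use the same notation for monomials in variables $X=(X_2,\dots,X_n)$.

\begin{proposition}\label{prop:pres}
There are polynomials
\begin{equation}\label{eq:rel}
r_i(t,X)=X_i^2+\sum_{|I|<2i,\ |I|\text{ even}} c_{i,I}\;t^{2i-|I|}\,X_I,\qquad 2\leq i\leq n,
\end{equation}
with $c_{i,I}\in\F$, such that $X_j\mapsto W_j$ induces an isomorphism
\begin{equation}\label{eq:presG}
\F[t,X]/(r_2,\dots,r_n)\cong H^*_{\Z_2}(M).
\end{equation}
Moreover, setting $\bar r_i(X)=r_i(1,X)$, we have
\begin{equation}\label{eq:presF}
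H^*(F)\cong\F[X]/(\bar r_2,\dots,\bar r_n),\qquad\dim H^*(F)=2^{n-1}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:hyp} and the Leray--Hirsch Theorem, the $2^{n-1}$ classes $W_I$ form a basis of $H^*_\Gamma(M)$ over $H^*(B\Gamma)$, both for $\Gamma=\Z_4$ and for $\Gamma=\Z_2$. In $H^*_{\Z_4}(M)$, write
\begin{equation*}
W_i^2=\sum_I\gamma_{i,I}\,W_I,\qquad \gamma_{i,I}\in H^{2i-|I|}(B\Z_4).
\end{equation*}
The coefficients of degree zero vanish, because $w_i^2=0$. By \eqref{eq:Z4}, those of odd degree vanish upon restriction to $\Z_2$. This gives relations $r_i(t,W)=0$ in $H^*_{\Z_2}(M)$ of the form \eqref{eq:rel}.

Grade the left side of \eqref{eq:presG} by $\deg X_j=j$. Modulo $t$, it is spanned by the $X_I$. By the graded Nakayama Lemma, these generate it as an $\F[t]$-module. They are mapped to a basis, so \eqref{eq:presG} is an isomorphism. Finally, \eqref{eq:presF} follows from \eqref{eq:local}.
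\end{proof}

In particular, $F$ is nonempty. Fix a component $F_0$, of codimension $c$, and a point $x\in F_0$. By \eqref{eq:restr}, the composition $\F[X]\to H^*(F)\to H^*(\{x\})=\F$ is evaluation at the point $a=(a_2,\dots,a_n)$, where $a_j=\binom cj \bmod 2$. As $c$ is even,
\begin{equation}\label{eq:a}
a_j=0\ \text{ for all odd } j,\qquad\text{and}\qquad \bar r_i(a)=0\ \text{ for all } i.
\end{equation}
The ring $H^*(F)$ is the product of the cohomology rings of the components of $F$, each of which is local. So, denoting by $S$ the localization of $\F[X]$ at the maximal ideal of $a$, we have
\begin{equation}\label{eq:presF0}
H^*(F_0)\cong S/(\bar r_2,\dots,\bar r_n).
\end{equation}

\subsection{Vanishing of linear terms}
A linear term in one of the relations in \eqref{eq:presF0} would make one of the generators redundant. The heart of the proof is that this does not occur. We write $\partial_j$ for the formal derivative with respect to $X_j$.

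\begin{claim}\label{claim}
We have $\partial_j\bar r_i(a)=0$ for all $2\leq i,j\leq n$.
\end{claim}

\begin{proof}
Note that $\partial_j(X_i^2)=0$. First, let $j$ be odd. If $j\in I$ and $|I|$ is even, then $I\setminus\{j\}$ contains an odd number, so $\partial_jX_I=X_{I\setminus\{j\}}$ vanishes at $a$ by \eqref{eq:a}. Thus, by \eqref{eq:rel},
\begin{equation}\label{eq:odd}
\partial_j\bar r_i(a)=0\quad\text{for all $i$ and all odd $j$.}
\end{equation}

For even $j$, we use the derivation $\Sq^1$ of $H^*_{\Z_2}(M)$. The group $H^1_{\Z_2}(M)$ is spanned by $t$, and $W_1$ restricts to $c\,t=0$ at $x$, so $W_1=0$. Wu's formula then gives
\begin{equation*}
\Sq^1W_j=W_{j+1}\ \text{ if $j$ is even},\qquad \Sq^1W_j=0\ \text{ if $j$ is odd}.
\end{equation*}
Since $n$ is odd, $W_{j+1}$ is one of the generators $W_2,\dots,W_n$ whenever $2\leq j\leq n$ is even. Only even powers of $t$ appear in \eqref{eq:rel}, and $\Sq^1$ annihilates them. Applying $\Sq^1$ to the relation $r_i(t,W)=0$, we obtain
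\begin{equation*}
\sum_{h\text{ even}}W_{h+1}\,(\partial_hr_i)(t,W)=0.
\end{equation*}
Using \eqref{eq:presG} and setting $t=1$, we find polynomials $q_2,\dots,q_n\in\F[X]$ such that
\begin{equation}\label{eq:syzygy}
\sum_{h\text{ even}}X_{h+1}\,\partial_h\bar r_i=\sum_{s=2}^n q_s\,\bar r_s.
\end{equation}
Given an even $j$, apply $\partial_{j+1}$ to \eqref{eq:syzygy} and evaluate at $a$. The left side yields $\partial_j\bar r_i(a)$, since $a_{h+1}=0$ for all even $h$. The right side yields $0$, by \eqref{eq:a} and \eqref{eq:odd}.
\end{proof}

\subsection{Counting degrees}
In view of Proposition~\ref{prop:SW}, the following contains Theorem~\ref{mainthmB}.

\begin{proposition}\label{prop:fixed}
The set $F$ is nonempty and connected, and a minimal set of homogeneous generators of $H^*(F)$ has $2m$ elements. Denoting their degrees by $d_1\leq\dots\leq d_{2m}$, we have:
\begin{enumerate}
\item[\rm (i)] $\dim F\geq d_1+\dots+d_{2m}$;
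\item[\rm (ii)] $2\dim F-\dim M\geq m$;
\item[\rm (iii)] $2\dim F-\dim M\geq 3m$, if $F$ is orientable.
\end{enumerate}
\end{proposition}

\begin{proof}
The ring $S$ in \eqref{eq:presF0} is regular, of dimension $n-1=2m$. By \eqref{eq:a} and Claim~\ref{claim}, all $\bar r_i$ lie in the square of its maximal ideal. So Lemma~\ref{lem:ci} applies to $A=H^*(F_0)$, with $l=2m$. It gives $\dim H^*(F_0)\geq2^{n-1}$, hence $F=F_0$ by \eqref{eq:presF}. It also gives the number of generators, and (i).

By \eqref{eq:presF} and \eqref{eq:restr}, the ring $H^*(F)$ is generated by the classes $w_j(TF)$ and $w_j(\nu)$. Therefore, at most two of the $d_i$ are equal to any given integer. Since $M$ is orientable, $w_1(TF)=w_1(\nu)$, so at most one of them is equal to $1$. It follows that $d_i\geq\lfloor i/2\rfloor+1$, and
\begin{equation*}
\dim F\geq\sum_{i=1}^{2m}\big(\lfloor i/2\rfloor+1\big)=m^2+2m.
\end{equation*}
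If $F$ is orientable, then no $d_i$ is equal to $1$. In this case $d_i\geq\lceil i/2\rceil+1$, and
\begin{equation*}
\dim F\geq\sum_{i=1}^{2m}\big(\lceil i/2\rceil+1\big)=m^2+3m.
\end{equation*}
Comparing with \eqref{eq:dimM}, we obtain (ii) and (iii).
\end{proof}

\section{No room for symmetry}\label{sec:final}

It remains to bring in the curvature assumption. Recall that the components of the fixed point set of an isometry are totally geodesic.

\begin{theorem}\label{thm:SUSO}
Let $M$ be a closed manifold satisfying \eqref{eq:hyp} with $n=2m+1\geq3$, such as $\SU(n)/\SO(n)$. A Riemannian metric on $M$ with $\Ric_k>0$ for some $1\leq k\leq m$ has no isometry of order $4$.
\end{theorem}

\begin{proof}
Suppose $\phi$ is such an isometry, and let $F$ be the fixed point set of $\phi^2$. By Propositions~\ref{prop:conn} and \ref{prop:fixed}~(ii), the inclusion $F\hookrightarrow M$ is $\ell$-connected, where
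\begin{equation*}
\ell=2\dim F-\dim M+2-k\geq m+2-k\geq2.
\end{equation*}
Hence $H^1(F)\cong H^1(M)=0$, so $F$ is orientable. Proposition~\ref{prop:fixed}~(iii) now improves the above estimate to
\begin{equation*}
\ell\geq3m+2-k\geq n+1.
\end{equation*}
Thus, the ring homomorphism $H^*(M)\to H^*(F)$ is bijective in all degrees up to $n$. By \eqref{eq:hyp}, the ring $H^*(F)$ then has an indecomposable element in each of the degrees $2,\dots,n$. Proposition~\ref{prop:fixed}~(i) gives $\dim F\geq2+\dots+n=\dim M$. So $\phi^2$ is the identity, a contradiction.
\end{proof}

\begin{theorem}\label{thm:G2}
A Riemannian metric with $\sec>0$ on $M=\G_2/\SO(4)$ has no isometry of order $2$.
\end{theorem}

\begin{proof}
Suppose there is one, with fixed point set $F$. It preserves orientation, because $M$ has signature $\pm1$. So the components of $F$ have dimension $0$, $2$, $4$, or $6$. The Euler characteristic $\chi(F)$ is the Lefschetz number of the involution, and $H^*(M;\Q)$ is $3$-dimensional. Hence $\chi(F)$ is odd and $\chi(F)\leq3$. In particular, $F\neq\emptyset$.

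A fixed point provides a section of $M_{\Z_2}\to B\Z_2$. Since $H^1(M)=0$, the Serre spectral sequence shows that $u_2$ extends to a class in $H^2_{\Z_2}(M)$. By \eqref{eq:G2}, so does $u_3=\Sq^1u_2$ in degree $3$, and $H^*_{\Z_2}(M)\to H^*(M)$ is surjective. The Leray--Hirsch Theorem and \eqref{eq:local} yield $\dim H^*(F)=\dim H^*(M)=7$. As $\chi(F)\leq3$, some component $F_0$ has nonzero cohomology in an odd degree.

Next, $F_0$ is orientable. This is a special case of a theorem of Edmonds~\cite{edmonds}, and it can be seen directly as follows. Since $w_2(TM)=0$ and $H^1(M)=0$, the class $W_2$ is a multiple of $t^2$. On the other hand, by \eqref{eq:restr}, the coefficient of $t$ in $W_2|_{F_0}$ is
\begin{equation*}
c\,w_1(TF_0)+(c-1)\,w_1(\nu)=w_1(\nu)=w_1(TF_0).
\end{equation*}
So $w_1(TF_0)=0$, and $F_0$ is simply connected by Synge's Theorem.

By Poincar\'e duality, simply connected closed manifolds of dimension $0$, $2$, or $4$ have no cohomology in odd degrees. Thus $\dim F_0=6$, and $F_0\hookrightarrow M$ is $5$-connected by Proposition~\ref{prop:conn}. Then $H^3(F_0)\cong H^3(M)\cong\F$, so $\chi(F_0)$ is odd by Poincar\'e duality. This is impossible for a closed orientable $6$-manifold.
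\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthmA}]
The isometry group of a closed Riemannian manifold is a compact Lie group. If it is infinite, then it contains a circle, and hence elements of orders $2$ and $4$. For a metric with $\sec>0$, this contradicts Theorem~\ref{thm:SUSO} if $M=\SU(n)/\SO(n)$, and Theorem~\ref{thm:G2} if $M=\G_2/\SO(4)$.
\end{proof}

\begin{remark}
For the Wu manifold $\SU(3)/\SO(3)$, there is a shortcut, which may be known to experts. This $5$-manifold is not a boundary, so the Five Halves Theorem of Boardman~\cite{boardman} shows that a nontrivial orientation-preserving involution has a fixed component of codimension $2$. In higher dimensions, that theorem guarantees at best $\dim F\geq\frac25\dim M$, which is too little for Proposition~\ref{prop:conn} to give any information.
\end{remark}

\begin{remark}\label{rem:sharp}
Both the parity of $n$ and the order of $\phi$ matter in Theorem~\ref{mainthmB}. If $n\geq4$ is even, let $A=\diag(iI_p,-iI_q)\in\SU(n)$, with $p=\frac n2+2$ and $q=\frac n2-2$. Since $A^2=-I$ is central and lies in $\SO(n)$, the matrix $A$ acts on $\SU(n)/\SO(n)$ as an involution, and a square root of $A$ in $\SU(n)$ acts with order $4$. This involution has no fixed points, because $A$ is not conjugate to a real matrix. If $n=2m+1$, complex conjugation is an involution of $M=\SU(n)/\SO(n)$ whose fixed components are the Grassmannians of $j$-planes in $\R^n$, with $j$ even. Their dimensions are at most $m^2+m<\frac12\dim M$.
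\end{remark}

\begin{thebibliography}{99}

\bibitem{AP} C.~Allday and V.~Puppe, \emph{Cohomological methods in transformation groups}, Cambridge Univ. Press, 1993.

\bibitem{AK} M.~Amann and L.~Kennard, \emph{On a generalized conjecture of Hopf with symmetry}, Compos. Math. \textbf{153} (2017), 313--322.

\bibitem{boardman} J.~M. Boardman, \emph{On manifolds with involution}, Bull. Amer. Math. Soc. \textbf{73} (1967), 136--138.

\bibitem{borel} A.~Borel, \emph{La cohomologie mod $2$ de certains espaces homog\`enes}, Comment. Math. Helv. \textbf{27} (1953), 165--197.

\bibitem{BoHi} A.~Borel and F.~Hirzebruch, \emph{Characteristic classes and homogeneous spaces, I}, Amer. J. Math. \textbf{80} (1958), 458--538.

\bibitem{bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BH} S.~Brendle and P.~K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

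\bibitem{edmonds} A.~L. Edmonds, \emph{Orientability of fixed point sets}, Proc. Amer. Math. Soc. \textbf{82} (1981), 120--124.

\bibitem{FR} F.~Fang and X.~Rong, \emph{Homeomorphism classification of positively curved manifolds with almost maximal symmetry rank}, Math. Ann. \textbf{332} (2005), 81--101.

\bibitem{FH} J.~B. Friedlander and S.~Halperin, \emph{An arithmetic characterization of the rational homotopy groups of certain spaces}, Invent. Math. \textbf{53} (1979), 117--133.

\bibitem{GW} L.~Guijarro and F.~Wilhelm, \emph{A softer connectivity principle}, Comm. Anal. Geom. \textbf{30} (2022).

\bibitem{hsiang} W.-Y. Hsiang, \emph{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem{HK} W.-Y. Hsiang and B.~Kleiner, \emph{On the topology of positively curved $4$-manifolds with symmetry}, J. Differential Geom. \textbf{29} (1989), 615--621.

\bibitem{jiang} X.~Jiang, \emph{Positive sectional curvature on $S^2\times S^3$ with full isometry group $\mathrm{Sp}(1)$}, arXiv:2612.24891.

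\bibitem{kennard} L.~Kennard, \emph{Positively curved metrics on symmetric spaces with large symmetry rank}, arXiv:1209.4627.

\bibitem{KWW} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{matsumura} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem{MT} M.~Mimura and H.~Toda, \emph{Topology of Lie groups, I and II}, Amer. Math. Soc., 1991.

\bibitem{nienhaus} J.~Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

\bibitem{rong} X.~Rong, \emph{Positively curved manifolds with almost maximal symmetry rank}, Geom. Dedicata \textbf{95} (2002), 157--182.

\bibitem{wilking} B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003), 259--297.

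\bibitem{circle} \emph{Positive sectional curvature and circle symmetry on products of spheres}, preprint, arXiv:2612.19318.

\end{thebibliography}

\end{document}
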